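# Interpolation inequalities under orthogonality constraints and optimal Cwikel–Lieb–Rozenblum constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a universal exponent $p_0$ with the following property. Whenever the generator of a positivity preserving semigroup satisfies a Sobolev inequality with exponent $p\ge p_0$, the optimal constant in the corresponding Cwikel–Lieb–Rozenblum inequality is exactly the constant for one bound state. This gives the optimal bound on the number of negative eigenvalues of $(-\Delta)^s-V$ in dimensions $d=1$, $2$ for $s$ close to $d/2$. It also gives the optimal bound on every eigenvalue of $-\Delta-V$ in the plane for $V\in\mathrm L^{1+\gamma}$ with $\gamma$ small, and improved interpolation inequalities for orthogonal families on the sphere.

## 1. Introduction

Let $\mathbb S^d$ be endowed with its uniform probability measure. For subcritical exponents $p>2$, one has the interpolation inequality [2, 3]
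$$\|\nabla u\|_2^2\ge\frac d{p-2}\left(\|u\|_p^2-\|u\|_2^2\right)\quad\forall\,u\in\mathrm H^1(\mathbb S^d).\tag{1}$$
Dolbeault, Esteban, Kowalczyk and Loss [6] studied improvements of (1), with spectral theory and the stability of matter among their motivations. They asked how spectral estimates and orthogonality constraints can improve such inequalities when $p>2$.

By duality, (1) is a bound on the lowest eigenvalue of a Schrödinger operator [7]. Bounds on the higher eigenvalues correspond to inequalities for several mutually orthogonal functions. Our aim is to determine exactly how much is gained from this orthogonality. For large $p$, the answer does not depend on the geometry.

Let $(X,\mu)$ be a $\sigma$-finite measure space and let $\mathsf t$ be a closed, densely defined, nonnegative quadratic form on the real space $\mathrm L^2(\mu)$, with domain $\mathcal H$. We assume that, for some $p>2$ and $S>0$,
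$$|u|\in\mathcal H,\qquad \mathsf t(|u|)\le\mathsf t(u),\qquad \mathsf t(u)\ge S\,\|u\|_p^2\qquad\forall\,u\in\mathcal H,\tag{H}$$
and we set
$$q:=\frac p{p-2}.$$
The first two conditions mean that the associated semigroup preserves positivity. They hold for Laplacians on manifolds and graphs, and for $(-\Delta)^s$ with $0<s<1$.

Let $N(V)$ be the maximal dimension of a subspace of $\mathcal H$ on which $\mathsf t(u)\le\int V u^2\,d\mu$. It bounds the number of nonpositive eigenvalues of the Schrödinger operator with potential $-V$. A *Cwikel–Lieb–Rozenblum (CLR) inequality* is an estimate
$$N(V)\le L\int_X V_+^q\,d\mu.\tag{2}$$
If $S$ is optimal in (H), potentials with one bound state show that $L\ge S^{-q}$. The question is whether several bound states can do better.

We first recall what is known. Lieb and Thirring [19] conjectured that a single bound state is optimal for small moments of the eigenvalues of $-\Delta-V$, which for the moment of order zero means $L=S^{-q}$. Glaser, Grosse and Martin [12] disproved this in $\mathbb R^d$ for $d\ge7$ and proved it for radial potentials in $\mathbb R^4$. In the abstract setting, (2) is due to Levin and Solomyak [16], who extended the method of Li and Yau [17]. Under a Markov assumption, Frank, Lieb and Seiringer [11] obtained $L\le e^{q-1}S^{-q}$. For two bound states, nodal domains give the sharp bound, as in [1]. To our knowledge, the optimal constant in (2) was not known for any of the operators $(-\Delta)^s$ on $\mathbb R^d$; see the survey [8].

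For positive moments $\gamma$, one bound state is optimal on the line when $\gamma=\frac12$ [13] and when $\frac12<\gamma<\frac32$ [21]. It is not optimal when $\gamma>\max\{0,2-\frac d2\}$ [9]. Constraints on a single function on the sphere lead to a different problem, for which we refer to [4, 10, 22].

The proof goes as follows.

1) A change of measure absorbs the potential. What remains is to show that a certain spectral density $\varrho$ has mean value at most $1$. The method of [17, 11] gives this up to a factor close to $1$ (Section 2). The whole difficulty is to remove that factor, uniformly in the number of bound states.

2) Truncation of supersolutions, a classical device for estimating Green functions [20], yields a Harnack inequality and a bound on products of three supersolutions (Section 3). We deduce that $\varrho\le1+o(1)$ outside a thin set, and we describe the points where $\varrho$ is close to $1$ (Section 4). For this we embed $X$ in a Hilbert space, as is done for higher order Cheeger inequalities [15].

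3) We extract disjoint *cells*, each carrying an almost optimal function for (H). On a cell, the desired inequality holds up to an error proportional to the interaction of the cell with its complement, with a factor $q-1$ (Section 5).

4) The deficits of the cells and the measure of the leftover set control all interactions. If the inequality failed, the leftover set would contain one more cell (Section 6).

We can now state the results.

**Theorem 1.1.** *There is a universal constant $p_0<\infty$ such that the following holds whenever* (H) *is satisfied with $p\ge p_0$. If $0\le V\in\mathrm L^q(\mu)$, $k\ge1$, and $u_1,\dots,u_k\in\mathcal H$ satisfy $\int V u_iu_j\,d\mu=\delta_{ij}$, then*
$$\|V\|_q\sum_{j=1}^k\mathsf t(u_j)\ge S\,k^{1+1/q}.\tag{3}$$
*As a consequence, for any $V\in\mathrm L^q(\mu)$,*
$$N(V)\le S^{-q}\int_XV_+^q\,d\mu,\tag{4}$$
*and the constant in* (4) *is optimal if $S$ is optimal in* (H).

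The proof is effective, but the value of $p_0$ that it produces is very large and we have not computed it. In particular, the Laplacian in $\mathbb R^3$, for which $p=6$, is not covered. Some restriction on $p$ is necessary: see Section 7.3.

**Corollary 1.** *Let $d=1$ or $2$ and $\frac d2-\frac d{p_0}\le s<\frac d2$. The number $N$ of negative eigenvalues of $(-\Delta)^s-V$ in $\mathrm L^2(\mathbb R^d)$ satisfies*
$$N\le\frac1{|\mathbb S^d|}\left(\frac{\Gamma(\frac d2-s)}{\Gamma(\frac d2+s)}\right)^{\frac d{2s}}\int_{\mathbb R^d}V_+^{\frac d{2s}}\,dx.$$
*The constant is optimal for each prescribed value of $N\ge1$.*

Let $E_1\le E_2\le\dots$ be the negative eigenvalues of $-\Delta-V$ in $\mathrm L^2(\mathbb R^2)$. Let $L^{(1)}_\gamma$ be the optimal constant in $|E_1|^\gamma\le L^{(1)}_\gamma\int V_+^{1+\gamma}dx$. For small $\gamma$, the next result solves Keller's problem [14] in the plane for every eigenvalue. It is the weak type form of the Lieb–Thirring conjecture in this range.

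**Corollary 2.** *If $0<\gamma\le\frac2{p_0-2}$, then*
$$k\,|E_k|^\gamma\le L^{(1)}_\gamma\int_{\mathbb R^2}V_+^{1+\gamma}\,dx,$$
*and the constant is optimal for each $k\ge1$.*

In terms of interpolation inequalities, orthogonality improves the constant by the factor $k^{1-2/p}$.

**Corollary 3.** *Assume* (H) *with $p\ge p_0$. Let $U=(u_1,\dots,u_k)\in\mathcal H^k\setminus\{0\}$ be such that the matrix $\big(\int|U|^{p-2}u_iu_j\,d\mu\big)_{i,j}$ is a multiple of the identity. Then*
$$\sum_{j=1}^k\mathsf t(u_j)\ge k^{1-2/p}\,S\,\|U\|_p^2.\tag{5}$$
*In particular, on $\mathbb S^d$ with $d=1$ or $2$, such a family satisfies*
$$\|\nabla U\|_2^2\ge d\,\|U\|_2^2\;\Phi\left(\frac{k^{1-2/p}\,\|U\|_p^2-\|U\|_2^2}{(p-2)\,\|U\|_2^2}\right)\tag{6}$$
*for $\Phi(s)=s$. The same holds for any convex $\Phi$ on $[0,\infty)$ with $\Phi(0)=0$ and $\Phi'(0)=1$ for which* (6) *is true when $k=1$.*

All these statements follow from a result on spaces of finite measure, which includes the cases of equality.

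**Theorem 1.2.** *Let $m$ be a nonzero finite measure on $X$. Let $\mathcal E$ be a form on $\mathrm L^2(m)$ satisfying* (H) *with $S=1$ and $p\ge p_0$. Then the associated operator $A$ has discrete spectrum $\lambda_1\le\lambda_2\le\dots$, and*
$$\sum_j(1+q-q\lambda_j)_+\le m(X).\tag{7}$$
*Moreover, for each $k$,*
$$\frac1k\sum_{j=1}^k\lambda_j\ge\left(\frac k{m(X)}\right)^{1/q}.\tag{8}$$
*Equality holds in* (8) *if and only if $X$ is the disjoint union of $k$ sets of equal measure whose indicator functions are eigenfunctions with eigenvalue $(k/m(X))^{1/q}$.*

## 2. A trace estimate and the resolvent kernel

In Sections 2 to 6 we work in the setting of Theorem 1.2, assuming at first only that $p\ge8$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $\mathrm L^2(m)$, and set
$$\alpha:=q-1\le\tfrac13,\qquad\mathcal Q(f):=\mathcal E(f)+\|f\|^2,\qquad R:=(A+1)^{-1}.$$
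The letter $C$ and the symbol $O(\cdot)$ refer to numerical constants, independent of all parameters.

By Hölder's inequality, $A\ge m(X)^{-1/q}$ and $\|f\|_t^2\le\mathcal Q(f)$ for $2\le t\le p$. The inequality $\mathcal E(|f|)\le\mathcal E(f)$ gives $\mathcal Q(f_+,f_-)\le0$. By the first Beurling–Deny criterion [5, Theorem 1.3.2], it also implies that $(A+W)^{-1}$ preserves positivity for any bounded $W\ge0$.

For a measurable set $Y$, consider on $\mathrm L^2(Y)$ the operators
$$K_Y:=1_YA^{-1}1_Y\ \ge\ R_Y:=1_YR\,1_Y.$$
The next lemma shows that they are compact. We denote their eigenvalues, in nonincreasing order, by $\kappa_j(Y)$ and $r_j(Y)$, completed by zeros if $\mathrm L^2(Y)$ is finite dimensional.

**Lemma 2.1.** *The operator $K_Y$ is compact, and*
$$\frac{r_1}{1-r_1}\le\kappa_1\le m(Y)^{1/q},\qquad\kappa_1+r_2\le m(Y)+2\alpha,\qquad\sum_jr_j^2\le9\,m(Y).\tag{9}$$

*Proof.* We adapt the argument of [17, 11]. By duality and Hölder's inequality,
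$$\langle f,K_Yf\rangle\le\|f\|_{p/(p-1)}^2\le\big(\|f\|_1^2\big)^{1/q}\big(\|f\|^2\big)^{\alpha/q}.\tag{10}$$
This gives $\kappa_1\le m(Y)^{1/q}$. The lower bound on $\kappa_1$ is Jensen's inequality, since $A^{-1}=R/(1-R)$.

Let $A_Y:=K_Y^{-1}$. The resolvent identity gives $(A_Y+\beta)^{-1}=1_Y(A+\beta1_Y)^{-1}1_Y$ for $\beta\ge0$. Hence $e^{-tA_Y}$ preserves positivity.

Take a finite partition of $Y$ and let $g_i$ be the $\mathrm L^2$ normalized indicator functions of its elements. Set $f_i:=e^{-tA_Y/2}g_i\ge0$ and $H(t):=\sum_i\langle f_i,K_Yf_i\rangle$. Then $-H'=\sum_i\|f_i\|^2$, and Bessel's inequality gives
$$\sum_i\|f_i\|_1^2=\sum_i\langle g_i,e^{-tA_Y/2}1_Y\rangle^2\le m(Y).$$
By (10) and Hölder's inequality, $H^q\le m(Y)\,(-H')^\alpha$. Integrating, we get $H(t)\le(\alpha/t)^\alpha\,m(Y)$. Taking the supremum over all partitions shows that $K_Ye^{-tA_Y}$ is of trace class, with
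$$\sum_j\kappa_j\,e^{-t/\kappa_j}\le(\alpha/t)^\alpha\,m(Y).$$
The choice $t=\alpha$ and the inequality $\kappa e^{-\alpha/\kappa}\ge\kappa-\alpha$ give the second estimate. For any $t>0$, at most $e\,t^{-q}m(Y)$ of the $\kappa_j$ exceed $t$. Since $r_j\le\min\{\kappa_j,1\}$ and $q\le\frac43$, the third estimate follows. $\square$

The numbers $r_j(Y)$ are also the eigenvalues of the form $\int_Yf^2\,dm$ with respect to $\mathcal Q$. If $\Pi_n$ is the projection onto the first $n$ eigenfunctions of $R_Y$, then
$$\|(1_Y-\Pi_n)f\|^2\le r_{n+1}(Y)\,\mathcal Q(f)\quad\forall\,f\in\mathcal H.\tag{11}$$

With $Y=X$, the lemma shows that $R$ is a Hilbert–Schmidt operator. Thus $A$ has discrete spectrum and $\mathrm L^2(m)$ is separable. The kernel of $R$ is symmetric and nonnegative. After discarding a null set, we have
$$0\le F_x:=R(x,\cdot)\in\mathrm L^2(m)\quad\forall\,x\in X.$$
For $h$ in the domain of $A$, we always use the representative $h(x)=\langle F_x,(A+1)h\rangle$.

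Let $(e_j)$ be an orthonormal basis of eigenfunctions of $A$, and define
$$\omega(\lambda):=(1+q-q\lambda)_+,\qquad\varrho(x):=\sum_j\omega(\lambda_j)\,e_j(x)^2.$$
Inequality (7) says that $\int_X\varrho\,dm\le m(X)$. Since $\omega(\lambda)\le q\,(2-\lambda)_+\le6\,(1+\lambda)^{-2}$, we have
$$\varrho(x)\le6\,\|F_x\|^2.\tag{12}$$

## 3. Supersolutions

A *supersolution* is a function $0\le f\in\mathcal H$ such that $\mathcal Q(f,h)\ge0$ for all $0\le h\in\mathcal H$. For instance, $Rg$ is a supersolution if $g\ge0$. For any $f\in\mathcal H$, the minimizer of $\mathcal Q$ on $\{\psi\in\mathcal H:\psi\ge|f|\}$ is a supersolution, and it satisfies $\mathcal Q(\psi)\le\mathcal Q(f)$.

If $f$ and $g$ are supersolutions and $h=f-g$, their minimum is $f\wedge g=f-h_+=g-h_-$. Therefore
$$\mathcal Q(f\wedge g)=\mathcal Q(f,g)-\mathcal Q(f,h_-)-\mathcal Q(h_+,g)+\mathcal Q(h_+,h_-)\le\mathcal Q(f,g).\tag{13}$$

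### 3.1. A Harnack inequality

**Lemma 3.1.** *Let $\psi$ be a supersolution such that $\psi\ge\tau>0$ on a set $B$. Let $\Pi_n$ be the projection onto the first $n$ eigenfunctions of $R_B$. Then, for a.e. $y\in X$,*
$$\|(1_B-\Pi_n)F_y\|^2\le\Theta\,\psi(y)^2\quad\text{with}\quad\Theta:=11\,\tau^{-2}\big(r_{n+1}(B)+2^{-p}\big).$$

*Proof.* Let $f$ be a supersolution, $a:=\mathcal Q(f,\psi)$ and $s_0:=4a/\tau^2$. By (13), $\|f\wedge s\psi\|_p^2\le sa$ for all $s>0$. If $a=0$, then $f=0$ on $B$. Otherwise
$$\int_{B\cap\{f>s\psi\}}\psi^2\,dm\le\tau^{2-p}\,(a/s)^{p/2}=2^{-p}\,\tau^2\,(s_0/s)^{p/2}.$$
We multiply by $2(s-s_0)$ and integrate over $s>s_0$. As $p\ge8$, this gives
$$\int_B(f-s_0\psi)_+^2\,dm\le\tfrac{16}3\,2^{-p}\,\tau^{-2}a^2.$$
On the other hand, $\mathcal Q(f\wedge s_0\psi)\le4\tau^{-2}a^2$. Applying (11) to $f\wedge s_0\psi$, we obtain in both cases $\|(1_B-\Pi_n)f\|^2\le\Theta\,a^2$.

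For $f=R1_E$, this reads
$$\Big\|\int_E(1_B-\Pi_n)F_y\,dm(y)\Big\|\le\sqrt\Theta\int_E\psi\,dm.$$
The set $E$ is arbitrary, so we conclude by testing against a countable dense set of unit vectors. $\square$

### 3.2. Products of three supersolutions

We measure how thin a set $W$ is by
$$\theta(W):=\sup\Big\{\int_Wf^6\,dm\;:\;\mathcal Q(f)\le1\Big\}\le1.$$

**Lemma 3.2.** *If $f_1$, $f_2$, $f_3$ are supersolutions, then*
$$\int_W(f_1f_2f_3)^2\,dm\le48\,\theta(W)\,\mathcal Q(f_1,f_2)\,\mathcal Q(f_2,f_3)\,\mathcal Q(f_3,f_1).\tag{14}$$
*Moreover, for any measurable set $Y$,*
$$\int_W\|1_YF_x\|^6\,dm(x)\le C\,\theta(W)\,m(Y).\tag{15}$$

*Proof.* If one of the three mutual energies vanishes, then $f_1f_2f_3=0$ by (13). Otherwise, by homogeneity, we may assume that all three are equal to $1$.

For $j\ge0$, let $w_j:=f_2\wedge2^{-j}f_1$, so that $\mathcal Q(w_j)\le2^{-j}$. On the set where $f_3\le f_2$ and $2^jf_2\le f_1<2^{j+1}f_2$, we have $(f_1f_2f_3)^2\le4^{j+1}w_j^6$. This set therefore contributes at most $4^{j+1}8^{-j}\,\theta(W)$. Summing over $j$ and over the six orderings gives (14).

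Let $g_i$ be the normalized indicator functions of a finite partition of $Y$, and let $M_{ij}:=\langle g_i,Rg_j\rangle$. Then $0\le M\le1$. Summing (14) over all triples of functions $Rg_i$, we get
$$\int_W\Big(\sum_i\langle F_x,g_i\rangle^2\Big)^3dm(x)\le48\,\theta(W)\operatorname{Tr}M^3\le48\,\theta(W)\operatorname{Tr}R_Y^2.$$
Refining the partition and using (9) gives (15). $\square$

## 4. Pointwise estimates of the spectral density

For $\delta\in(0,1)$, let $B_\delta(x):=\{y\in X:\|F_y-F_x\|\le\delta\}$. We first show that these balls have measure bounded from below, except when $x$ lies in a thin set.

**Lemma 4.1.** *There are constants $c(\delta)>0$ and $p(\delta)$, depending only on $\delta$, such that for $p\ge p(\delta)$ the set*
$$Z:=\{x\in X\;:\;m(B_\delta(x))<c(\delta)\}$$
*satisfies $\theta(Z)\le\delta$.*

*Proof.* It is enough to estimate $\int_Z\psi^6\,dm$ for a supersolution $\psi$ with $\mathcal Q(\psi)\le1$. Define $\tau$ and $\beta$ by $\tau^4=\delta/2$ and $3\beta=(\delta/2)^4$. The set $B:=\{\psi\ge\tau\}$ has measure at most $\tau^{-2}$. Since $\|\psi\|\le1$ and $\|\psi\|_8\le1$,
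$$\int_Z\psi^6\,dm\le\tau^4+m(Z\cap B)^{1/4}.$$
We have to show that $m(Z\cap B)\le3\beta$.

By (9), $r_{n+1}(B)\le3/(\tau\sqrt n)$. We can thus choose $n$ and $p(\delta)$, depending only on $\delta$, so that $\Theta\le\beta\,\delta^2/9$ in Lemma 3.1.

For $x\in B$, let $F'_x$ be the corresponding row of the kernel of $\Pi_nR$. These vectors lie in a space of dimension at most $n$. Computing Hilbert–Schmidt norms, we find
$$\int_B\|F'_x\|^2\,dm\le n,\qquad\int_B\|F_x-F'_x\|^2\,dm=\int_X\|(1_B-\Pi_n)F_y\|^2\,dm\le\Theta.$$
Outside a subset of $B$ of measure at most $2\beta$, we therefore have $\|F'_x\|^2\le n/\beta$ and $\|F_x-F'_x\|\le\delta/3$.

Divide the ball of radius $\sqrt{n/\beta}$ in $\mathbb R^n$ into $J=J(\delta)$ pieces of diameter at most $\delta/3$. This divides the rest of $B$ into $J$ sets. Each of them is contained in $B_\delta(x)$ for any of its points $x$, so those which meet $Z$ have measure less than $c(\delta)$. The choice $c(\delta):=\beta/J$ completes the proof. $\square$

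We increase $p(\delta)$ so that $\alpha\le\delta$ and $c(\delta)^{-1/p}\le1+\delta$ for all $p\ge p(\delta)$.

**Lemma 4.2.** *Let $p\ge p(\delta)$ and $x\notin Z$. Then $\varrho(x)\le1+C\delta$. If in addition $\varrho(x)\ge1-\sigma$ for some $\sigma\in[\delta,1)$, then*
$$\big|\,\|F_x\|-\tfrac12\,\big|+\big\|RF_x-\tfrac12F_x\big\|\le C\sqrt\sigma\tag{16}$$
*and, for any $g\in\mathrm L^2(m)$,*
$$\int_X\big|Rg-2\,\langle F_x,g\rangle\,F_x\big|\,F_x\,dm\le C\sqrt\sigma\,\|g\|.\tag{17}$$

*Proof.* Let $\ell(f)$ be the mean value of $f$ on $B_\delta(x)$. By (H), $|\ell(f)|\le(1+\delta)\sqrt{\mathcal E(f)}$. Hence $\ell=\mathcal E(v,\cdot)$ for some $v\in\mathcal H$ with $\mathcal E(v)\le(1+\delta)^2$. For $h$ in the domain of $A$, we have
$$|h(y)-h(x)|\le\delta\,\|(A+1)h\|\quad\forall\,y\in B_\delta(x).\tag{18}$$

Let $P$ be the spectral projection of $A$ on $[0,2]$ and let $u:=\sum_{\lambda_j\le2}e_j(x)\,e_j$. For $h$ in the range of $P$, we have $h(x)=\langle u,h\rangle$, so that
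$$|\ell(h)-\langle u,h\rangle|\le3\delta\,\|h\|.\tag{19}$$
Taking $h=u$ gives first $\|u\|\le C$, and then
$$\frac{\varrho(x)}q\le2\|u\|^2-\mathcal E(u)\le2\,\mathcal E(v,u)-\mathcal E(u)+C\delta\le1+C\delta-\mathcal E(u-v).$$
This proves the first claim.

Assume now that $\varrho(x)\ge1-\sigma$. The same chain of inequalities gives $\mathcal E(u-v)\le C\sigma$ and $2\|u\|^2-\mathcal E(u)=1+O(\sigma)$. For any $f\in\mathcal H$,
$$\ell(f)-\langle u,f\rangle=\mathcal E(v-u,f)+\langle Au-u,f\rangle.$$
With $f=Au-u$, this identity and (19) give $\|Au-u\|\le C\sqrt\sigma$. It follows that
$$u(x)=\|u\|^2=1+O(\sqrt\sigma),\qquad\|Ru-\tfrac12u\|\le C\sqrt\sigma,$$
and
$$|\ell(f)-\langle u,f\rangle|\le C\sqrt{\sigma\,\mathcal Q(f)}\quad\forall\,f\in\mathcal H.\tag{20}$$
Applying (18) and (20) to $Rg$, for arbitrary $g$, we get $\|F_x-Ru\|\le C\sqrt\sigma$. Thus $\|2F_x-u\|\le C\sqrt\sigma$, and (16) follows.

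Finally, consider $f:=|Rg-\langle F_x,g\rangle\,u|$. It satisfies $\mathcal Q(f)\le C\|g\|^2$ by (H), and $f\le C\sqrt\sigma\,\|g\|$ on $B_\delta(x)$ by (18). Then (20) gives $\langle u,f\rangle\le C\sqrt\sigma\,\|g\|$. Replacing $u$ by $2F_x$ in both places yields (17). $\square$

## 5. Cells

For small $\eta>0$, we call a set $\Omega$ an *$\eta$-bubble* if
$$m(\Omega)\le1+\eta\quad\text{and}\quad r:=r_1(\Omega)\ge\tfrac12-\eta.$$
Let $\phi\ge0$ be a normalized first eigenfunction of $R_\Omega$, extended by $0$, and set
$$\psi:=R\phi/r,\qquad\xi:=1_{\Omega^c}\,\psi,\qquad\varepsilon:=\|\xi\|.$$
Then $\psi=\phi+\xi$ is a supersolution. The number $\varepsilon$ measures the interaction of $\Omega$ with its complement.

If $\alpha\le\eta$, then
$$\big|r-\tfrac12\big|+|m(\Omega)-1|+r_2(\Omega)+\varepsilon^2+\|\phi-1_\Omega\|^2\le C\eta.\tag{21}$$
Indeed, the first three terms are controlled by (9). Since $\mathcal Q(\psi)=1/r$, we have
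$$m(\Omega)^{-1/q}\le\|\phi\|_p^2\le\mathcal E(\psi)=\tfrac1r-1-\varepsilon^2.$$
This gives $\varepsilon^2\le C\eta$ and $\|\phi\|_p\le1+C\eta$. By Hölder's inequality, $\int_\Omega(\phi^2-1)^2\,dm\le C\eta$, which controls the last term.

A *cell* is an $\eta$-bubble such that $\psi\ge\frac1{20}$ a.e. on $\Omega$. Here $\eta$ is a numerical constant, chosen small enough for Sections 5.2 and 5.3. We assume from now on that $\alpha\le\eta$.

### 5.1. Construction

**Lemma 5.1.** *There is $\eta_0\in(0,\eta)$, depending only on $\eta$, with the following property. If $\alpha\le\eta_0$ and a set $Y$ contains an $\eta_0$-bubble, then $Y$ contains a cell $\Omega$ such that $\psi\le\frac1{10}$ a.e. on $Y\setminus\Omega$.*

*Proof.* In this proof, $o(1)$ refers to the limit $\eta_0\to0$. Let $\Omega_0\subset Y$ be the given bubble. Let $f_0\ge0$ be the multiple of its function $\psi$ such that $\mathcal Q(f_0)=2$. By (21), $\|f_0-1_{\Omega_0}\|=o(1)$.

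With $b:=\frac1{15}$, we maximize
$$\mathcal J(f):=\int_Y(f^2-b^2)_+\,dm\quad\text{on}\quad\mathcal C:=\big\{f\in\mathcal H:\mathcal Q(f)\le2,\ \mathcal Q(f-f_0)\le(b/4)^2\big\}.$$
The set $\mathcal C$ is compact in $\mathrm L^2(m)$, so there is a maximizer $f$. Let $\Omega:=Y\cap\{|f|>b\}$.

By (H), the set $\{|f-f_0|>b/2\}$ has measure at most $2^{-p}=o(1)$. Hence $m(\Omega\,\triangle\,\Omega_0)=o(1)$ and $\int_\Omega f_0^2\,dm=1+o(1)$. In particular, $\Omega$ is an $o(1)$-bubble.

Let $r$ and $\psi$ now be associated with $\Omega$. The function $f_1:=\sqrt{2r}\,\psi$ maximizes $\int_\Omega h^2\,dm$ under the constraint $\mathcal Q(h)\le2$. The number $\beta:=\frac12\mathcal Q(f_0,f_1)$ lies in $[0,1]$, and
$$1+o(1)=\int_\Omega f_0^2\,dm\le2r\beta^2+2\,r_2(\Omega).$$
By (21), $\beta=1+o(1)$, so that $f_1\in\mathcal C$ if $\eta_0$ is small. Then
$$\mathcal J(f_1)\ge\int_\Omega(f_1^2-b^2)\,dm\ge\int_\Omega(f^2-b^2)\,dm=\mathcal J(f)\ge\mathcal J(f_1).$$
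Equality in the first step means that $f_1\ge b$ on $\Omega$ and $f_1\le b$ on $Y\setminus\Omega$. Since $2r=1+o(1)$, the lemma follows. $\square$

### 5.2. The inequality on a cell

Let $\Omega$ be a cell and let $\Pi$ be the projection onto $\phi$. Since $2^{-p}\le\alpha$, Lemma 3.1 gives
$$\|(1_\Omega-\Pi)F_y\|^2\le C\,\big(r_2(\Omega)+\alpha\big)\,\psi(y)^2\quad\text{for a.e. }y.\tag{22}$$
We also have $\langle F_y,\phi\rangle=r\,\psi(y)$. For $\eta$ small, (21) and (22) imply that
$$\|1_\Omega F_y\|^2\le2\,\langle F_y,\phi\rangle^2\le\psi(y)^2\quad\text{for a.e. }y.\tag{23}$$

Let $\nu$ be the spectral measure of $A$ associated with $\phi$. We define the *deficit* of the cell by
$$D:=m(\Omega)^{1/q}-\int(2-\lambda)_+\,d\nu=\Big(m(\Omega)^{1/q}-\langle\phi,A^{-1}\phi\rangle\Big)+\int\Big(\frac1\lambda-(2-\lambda)_+\Big)\,d\nu.\tag{24}$$
Both terms on the right are nonnegative.

**Lemma 5.2.** *If $\eta$ is small enough, every cell satisfies*
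$$\int_\Omega\varrho\,dm\le m(\Omega)-\tfrac12D+C\,\alpha\,\varepsilon^2\tag{25}$$
*and*
$$\langle\xi,R\,\xi\rangle\le C\,(D+\varepsilon^4).\tag{26}$$

*Proof.* We shall use the identity $(R-r)\phi=r\,\xi$. Let us write
$$\int_\Omega\varrho\,dm=\int\omega\,d\nu+\operatorname{Tr}\big[(1_\Omega-\Pi)\,\omega(A)\big].$$

*First term.* For $\lambda>\frac32$ we have $(1+\lambda)^{-1}<\frac25$, so that $\nu(\lambda>\frac32)\le C\varepsilon^2$ by Chebyshev's inequality. Moreover,
$$\omega(\lambda)\le1+q\,\big((2-\lambda)_+-1\big)+\alpha\,1_{\lambda>3/2}.$$
Since $1+q(t-1)\le t^q$ for $t\ge0$, we obtain
$$\int\omega\,d\nu\le m(\Omega)-D+C\,\alpha\,\varepsilon^2.$$

*Second term.* As before, let $P$ be the spectral projection of $A$ on $[0,2]$, and set $T:=(1_\Omega-\Pi)P$. The second term is at most $3\,\|T\|_{\rm HS}^2$. Since $\Pi$ commutes with $R_\Omega$,
$$TR=R_\Omega T+(1_\Omega-\Pi)\,R\,1_{\Omega^c}P.$$
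As $R\ge\frac13$ on the range of $P$, we deduce from (22) that
$$\tfrac13\,\|T\|_{\rm HS}\le r_2\,\|T\|_{\rm HS}+C\sqrt{r_2+\alpha}\;\varepsilon.$$
By (21), this gives $\|T\|_{\rm HS}^2\le C(r_2+\alpha)\,\varepsilon^2$. By (9) and (24),
$$r_2\le m(\Omega)-\langle\phi,A^{-1}\phi\rangle+2\alpha\le D+C\alpha.$$
The second term is thus at most $C(D+\alpha)\,\varepsilon^2$. Since $\varepsilon^2\le C\eta$, (25) follows.

*Proof of* (26). With $t=(1+\lambda)^{-1}$, one has $t\,(t-\frac12)^2\le\frac1\lambda-(2-\lambda)_+$. Hence $\|R^{1/2}(R-\frac12)\phi\|^2\le D$. By the Cauchy–Schwarz inequality,
$$\big|r\,(r-\tfrac12)+r^2\varepsilon^2\big|=\big|\langle\phi,R\,(R-\tfrac12)\phi\rangle\big|\le\sqrt D.$$
Therefore
$$r\,\|R^{1/2}\xi\|=\|R^{1/2}(R-r)\phi\|\le\sqrt D+\big|r-\tfrac12\big|\le C\,\big(\sqrt D+\varepsilon^2\big).\qquad\square$$

### 5.3. Interactions

Assume that $\alpha\le\eta_0$. Starting from $X$, we remove a cell given by Lemma 5.1 as long as the remaining set contains an $\eta_0$-bubble. By (21), the process stops after finitely many steps. We obtain a partition
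$$X=\Omega_1\cup\dots\cup\Omega_n\cup Y,\qquad n\ge0,$$
in which *$Y$ contains no $\eta_0$-bubble and $\psi_k\le\frac1{10}$ on $Y$ for every $k$*. Here the index $k$ refers to the cell $\Omega_k$, and we write $r^{(k)}:=r_1(\Omega_k)$. Set
$$a_{kl}:=\mathcal Q(\psi_k,\psi_l)=\frac{\langle\psi_k,\phi_l\rangle}{r^{(l)}}=\frac{\langle\phi_k,R\,\phi_l\rangle}{r^{(k)}\,r^{(l)}}\quad\text{if }k\ne l,\qquad a_{kk}:=0,$$
and
$$\mathsf D:=\sum_kD_k,\qquad\mathsf E:=\sum_k\varepsilon_k^2,\qquad\mathsf I:=\sum_{k,l}a_{kl}^2,\qquad\Psi:=\sum_k\psi_k^2.$$
It is essential that the constants below do not depend on $n$.

**Lemma 5.3.** *If $\eta$ is small enough, then*
$$\int_W\big(\Psi-\tfrac1{50}\big)_+^3\,dm\le C\,\theta(W)\,\mathsf I\quad\text{for all }W\subset Y,\tag{27}$$
*and*
$$\mathsf I+\mathsf E\le C\,\big(\mathsf D+m(Y)\big).\tag{28}$$

*Proof.* On $Y$, each $\psi_k^2$ is at most $\frac1{100}$. Hence $(\Psi-\frac1{50})_+^3$ is at most the sum of $(\psi_j\psi_k\psi_l)^2$ over all ordered triples of distinct indices. By (14), the left side of (27) is at most $48\,\theta(W)\operatorname{Tr}a^3$. The $\phi_k$ are orthonormal, so the matrix $a$ has operator norm at most $C$. Thus $\operatorname{Tr}a^3\le C\,\mathsf I$, which proves (27).

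Since $\xi_k$ and the kernel of $R$ are nonnegative,
$$\langle\xi_k,R\,\xi_k\rangle\ge\sum_{l\ne k}\langle\xi_k,R_{\Omega_l}\,\xi_k\rangle\ge\sum_{l\ne k}r^{(l)}\,\langle\psi_k,\phi_l\rangle^2.$$
With (21) and (26), this gives
$$\mathsf I\le C\,(\mathsf D+\eta\,\mathsf E).$$
By (23) and Minkowski's inequality, $\|1_{\Omega_l}\psi_k\|\le\sqrt2\,\langle\psi_k,\phi_l\rangle$. Using (27) with $W=Y$, we get
$$\mathsf E=\sum_{k\ne l}\|1_{\Omega_l}\psi_k\|^2+\int_Y\Psi\,dm\le C\,\big(\mathsf I+m(Y)\big).$$
For $\eta$ small, the last two inequalities imply (28). $\square$

The numerical constants $\eta$ and $\eta_0$ are now fixed.

## 6. Proof of Theorem 1.2

Let $\delta\le\eta_0$ and $p\ge p(\delta)$. Assume that
$$\int_X\varrho\,dm\ge m(X).\tag{29}$$
We shall prove that $m(Y)=0$ and $\mathsf D=0$ if $\delta$ is smaller than a numerical constant. The exponent $p_0$ is then $p(\delta)$ for one such $\delta$. In this section, $o(1)$ denotes quantities bounded in absolute value by a universal function of $\delta$ which tends to $0$ with $\delta$.

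**1st step: the density on $Y$.** By (12) and (23), $\varrho(x)\le6\,\Psi(x)+6\,\|1_YF_x\|^2$ a.e. Let $Z$ be as in Lemma 4.1. Using Hölder's inequality, (15), (27) and (28), we find
$$\int_{Y\cap Z}\big(\varrho-\tfrac12\big)_+\,dm\le C\,m(Y)^{2/3}\,\delta^{1/3}\big(\mathsf I+m(Y)\big)^{1/3}\le C\,\delta^{1/3}\big(\mathsf D+m(Y)\big).\tag{30}$$
On $Y\setminus Z$, we have $\varrho\le1+C\delta$ by Lemma 4.2. We add (25) over all cells and use (28), (29), (30) and $\alpha\le\delta$. This gives
$$\tfrac12\,\mathsf D+\int_Y(1-\varrho)_+\,dm\le C\,\delta^{1/3}\big(\mathsf D+m(Y)\big).$$
For $\delta$ small, we conclude that
$$\mathsf D+\int_Y(1-\varrho)_+\,dm\le C\,\delta^{1/3}\,m(Y).\tag{31}$$

Suppose for a contradiction that $m(Y)>0$. Since $(\varrho-\frac12)_++(1-\varrho)_+\ge\frac12$, it follows from (30) and (31) that $m(Y\cap Z)=o(1)\,m(Y)$. Hence the set
$$G:=\big\{x\in Y\setminus Z\;:\;\varrho(x)\ge1-\delta^{1/6}\big\}$$
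satisfies $m(Y\setminus G)=o(1)\,m(Y)$. At every point of $G$, estimates (16) and (17) hold with $\sigma=\delta^{1/6}=o(1)$. We remove from $G$ the null set where (23) or the bound $\psi_k\le\frac1{10}$ fails for some $k$.

**2nd step: the points of $G$ barely interact with the cells.** Let $x\in G$. For $0\le j\le n$, set
$$g_j:=1_{\Omega_1\cup\dots\cup\Omega_j}\,F_x,\qquad b_j:=\|g_j\|^2=\langle F_x,g_j\rangle.$$
By the positivity of the kernel, (23) and $r^{(k)}\ge\frac25$,
$$\langle g_j,R\,g_j\rangle\ge\sum_{k\le j}r^{(k)}\,\langle F_x,\phi_k\rangle^2\ge\tfrac15\,b_j.$$
On the other hand, (17) gives $\langle g_j,R\,g_j\rangle\le2\,b_j^2+o(1)$. Thus $b_j\le\frac1{20}$ implies $b_j=o(1)$, with a bound independent of $j$. Now $b_0=0$, and $b_j-b_{j-1}\le\psi_j(x)^2\le\frac1{100}$ by (23). By induction, $b_n=o(1)$, that is,
$$\|1_{Y^c}F_x\|=o(1)\quad\forall\,x\in G.\tag{32}$$

**3rd step: a dichotomy.** Let $x,y\in G$ and $b:=4\,\langle F_x,F_y\rangle$, so that $0\le b\le1+o(1)$. We apply (17) at $x$ with $g=F_y$, and at $y$ with $g=F_x$. By (16), this gives
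$$\int_X|F_y-bF_x|\,F_x\,dm+\int_X|F_x-bF_y|\,F_y\,dm=o(1).$$
We also have the pointwise inequality
$$|1-b^2|\,\max\{F_x,F_y\}\le(1+b)\,\big(|F_y-bF_x|+|F_x-bF_y|\big).$$
Multiplying it by $\min\{F_x,F_y\}$ and integrating, we obtain $b\,|1-b^2|=o(1)$. Therefore
$$\operatorname{dist}\big(4\,\langle F_x,F_y\rangle,\{0,1\}\big)=o(1)\quad\forall\,x,y\in G.\tag{33}$$

**4th step: a bubble in $Y$.** We have
$$\int_Y\|1_YF_x\|_1\,dm(x)=\langle1_Y,R\,1_Y\rangle\le m(Y).$$
By the symmetry of the kernel, Hölder's inequality and (15),
$$\int_Y\|1_{Y\setminus G}\,F_x\|^2\,dm(x)=\int_{Y\setminus G}\|1_YF_y\|^2\,dm(y)=o(1)\,m(Y).$$
We can therefore choose $x\in G$ such that $\|1_YF_x\|_1\le4$ and $\|1_{Y\setminus G}F_x\|=o(1)$.

Let $f:=4RF_x\ge0$, so that $f(y)=4\,\langle F_x,F_y\rangle$. By (16) and (32),
$$\|f-2F_x\|=o(1),\qquad\|f\|=1+o(1),\qquad\mathcal Q(f)=2+o(1),\qquad\|1_{G^c}f\|=o(1).$$
Set $\Omega_0:=G\cap\{f>\frac12\}$. By (33), $f=1+o(1)$ on $\Omega_0$ and $f=o(1)$ on $G\setminus\Omega_0$. In particular,
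$$\int_{G\setminus\Omega_0}f^2\,dm=2\int_{G\setminus\Omega_0}f\,F_x\,dm+o(1)\le o(1)\,\|1_YF_x\|_1+o(1)=o(1).$$
It follows that $\int_{\Omega_0}f^2\,dm=1+o(1)$. Hence
$$m(\Omega_0)=1+o(1)\quad\text{and}\quad r_1(\Omega_0)\ge\frac{\int_{\Omega_0}f^2\,dm}{\mathcal Q(f)}=\frac12+o(1).$$
For $\delta$ small, $\Omega_0$ is an $\eta_0$-bubble contained in $Y$, a contradiction.

**5th step: conclusion.** Under (29), we have shown that $m(Y)=0$. Then $\mathsf D=0$ by (31) and $\mathsf E=0$ by (28), so that (25) gives $\int_X\varrho\,dm\le m(X)$. This proves (7).

It also describes the case of equality in (7). Since $D_k=0$, (24) shows that $A\phi_k=\phi_k$ and $m(\Omega_k)=1$. Then $\|\phi_k\|_p^2\le\mathcal E(\phi_k)=\|\phi_k\|^2$, which forces $\phi_k=1_{\Omega_k}$.

The hypotheses of the theorem and inequality (8) are invariant under the scaling $(A,m)\mapsto(tA,t^{-q}m)$. We may thus assume that $m(X)=k$. Then (7) gives
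$$k\,(1+q)-q\sum_{j=1}^k\lambda_j\le k,$$
which is (8). Equality in (8) implies equality in (7), and hence the announced decomposition. Conversely, such a decomposition gives $\lambda_k\le1$, so that (8) is an equality. $\square$

## 7. Sharp spectral estimates

### 7.1. Proof of Theorem 1.1

By homogeneity, we may take $S=1$. We may also assume that $V>0$ a.e. Indeed, we can add to $V$ a small multiple of a positive function of $\mathrm L^q(\mu)$, orthonormalize the $u_j$ again, and pass to the limit.

By (H), $\mathcal H$ embeds continuously and injectively in $\mathrm L^2(V\mu)$. Let us check that it is dense there. Summing a suitable series of absolute values, we find $h\in\mathcal H$ with $h>0$ a.e. If $0\le g\le h$ and $w_n\in\mathcal H$ converges to $g$ a.e., then $|w_n|\wedge h\to g$ in $\mathrm L^2(V\mu)$. Such functions $g$ span a dense subspace.

For $\epsilon>0$ and $u\in\mathcal H$, set
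$$dm:=V^q\,d\mu,\qquad f:=V^{-\frac1{p-2}}\,u,\qquad\mathcal E(f):=\mathsf t(u)+\epsilon\int_Xu^2\,d\mu.$$
Then $\int f^2\,dm=\int Vu^2\,d\mu$ and $\int|f|^p\,dm=\int|u|^p\,d\mu$. The form $\mathcal E$ is closed and densely defined on $\mathrm L^2(m)$, and it satisfies (H) with $S=1$.

The functions $f_j$ corresponding to the $u_j$ are orthonormal. By the variational principle and (8),
$$\sum_{j=1}^k\mathcal E(f_j)\ge\sum_{j=1}^k\lambda_j\ge\frac{k^{1+1/q}}{\|V\|_q}.$$
Letting $\epsilon\to0$ gives (3).

Suppose now that $\mathsf t(u)\le\int Vu^2\,d\mu$ on a subspace of dimension $k$. This subspace has a basis which is orthonormal in $\mathrm L^2(V_+\mu)$, and this basis satisfies $\mathsf t(u_j)\le1$. Then (3) gives $\|V_+\|_q\ge k^{1/q}$, which is (4).

Conversely, for $u\in\mathcal H$ with $\|u\|_p=1$, the potential $V=\mathsf t(u)\,|u|^{p-2}$ satisfies $N(V)\ge1$ and $\int V^q\,d\mu=\mathsf t(u)^q$. This proves the optimality. $\square$

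### 7.2. Proofs of the corollaries

*Corollary 1.* Since $0<s<1$, the form of $(-\Delta)^s$ satisfies (H) with $p=\frac{2d}{d-2s}\ge p_0$ and $q=\frac d{2s}$. By Lieb's theorem [18], the optimal constant is
$$S=\frac{\Gamma(\frac d2+s)}{\Gamma(\frac d2-s)}\,|\mathbb S^d|^{2s/d}.$$
The bound is then (4).

For the optimality, take $u\in C_c^\infty(\mathbb R^d)$ with $\|u\|_p=1$ and $\mathsf t(u)<S+\epsilon$. Let $u_1,\dots,u_N$ be translates of $u$ with disjoint supports, and let $V:=(S+\epsilon)\sum_j|u_j|^{p-2}$. For $i\ne j$, $\mathsf t(u_i,u_j)$ tends to $0$ as the supports move apart. For distant supports, there are thus at least $N$ negative eigenvalues, while $\int V^q\,dx=N\,(S+\epsilon)^q$. For small $\epsilon$, (4) shows that there are exactly $N$. $\square$

*Corollary 2.* Let $p=2+\frac2\gamma$, so that $q=1+\gamma$. Let $S_1$ be the optimal constant in (H) for the form $\|\nabla u\|_2^2+\|u\|_2^2$ on $\mathbb R^2$. By scaling, the form $\|\nabla u\|_2^2+z\,\|u\|_2^2$ satisfies (H) with $S=S_1z^{2/p}$. With $z=|E_k|$, inequality (4) gives
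$$k\,|E_k|^\gamma\le S_1^{-q}\int_{\mathbb R^2}V_+^{1+\gamma}\,dx.$$
The above construction, with $z=1$, shows that this constant is optimal for each $k$. In particular, it is equal to $L^{(1)}_\gamma$. $\square$

*Corollary 3.* Assume that $\|U\|_p=1$ and let $V:=|U|^{p-2}$. Then $\|V\|_q=1$, and the functions $\sqrt k\,u_j$ are orthonormal in $\mathrm L^2(V\mu)$. Hence (3) gives (5).

A function $\Phi$ as in the statement is a supremum of affine functions $s\mapsto as-b$ with $a\ge1$ and $b\ge0$. For each of them, the case $k=1$ of (6) implies that the form
$$\mathsf t(u)=\|\nabla u\|_2^2+d\,\Big(b+\frac a{p-2}\Big)\|u\|_2^2$$
satisfies (H) with $S=\frac{d\,a}{p-2}$. We apply (5) and take the supremum. The choice $\Phi(s)=s$ is admissible by (1). $\square$

### 7.3. Open problems

Theorem 1.2 cannot hold for all $p>2$. On $\mathbb S^5$, the operator $A=1-\frac4{15}\Delta$ satisfies (H) with $p=\frac{10}3$ and $S=1$, by the critical case of (1). Its first seven eigenvalues are $1$ and $\frac73$, the latter with multiplicity six. Their mean value $\frac{15}7$ is smaller than $7^{2/5}$, so (8) fails. Thus $p_0>\frac{10}3$.

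What is the smallest admissible $p_0$? A proof that $p_0\le6$ would give the optimal CLR constant for the Laplacian in $\mathbb R^3$. We also leave open whether $k\,|E_k|^\gamma$ can be replaced by $\sum_j|E_j|^\gamma$ in Corollary 2.
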